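\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\para}[1]{\par\medskip\noindent{\bf #1}\ }
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}

\title[Multiplicity of eigenvalues for simply connected membranes]
{The maximal multiplicity of eigenvalues\\ for simply connected membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $k$-th Dirichlet eigenvalue of a plane domain is known to have multiplicity at most $k$ when $k\ge3$. We show that for simply connected domains the largest possible multiplicity is exactly $\lfloor\sqrt{2k}+\frac12\rfloor$, for every $k$. For any fixed number of holes the largest multiplicity still has order $\sqrt k$.
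\end{abstract}

\maketitle

\section{Introduction and Statement of the Result}

Let $D\subset\R^2=\C$ be a bounded connected open set. Nothing is assumed about the regularity of its boundary. The \emph{holes} of $D$ are the bounded components of $\C\setminus D$. We study the fixed membrane problem
\begin{equation}
-\Delta u=\la_k u,\quad u\in H^1_0(D),\qquad \la_1<\la_2\le\la_3\le\dots\tag{1.1}
\end{equation}
Write $U(\la)$ for the real eigenspace of $\la$, and $m(\la_k)=\dim U(\la_k)$ for the \emph{multiplicity}. We ask how large $m(\la_k)$ can be when only $k$ and the topology of $D$ are given.

The first universal bounds came from nodal sets. After the work of Cheng \cite{Ch}, Nadirashvili \cite{Na} obtained $m(\la_k)\le 2k-1$. Hoffmann-Ostenhof, Michor and Nadirashvili \cite{HMN} stated
$$m(\la_k)\le 2k-3\quad\text{for}\quad k\ge3$$
for smooth domains. Berdnikov \cite{Be} found a gap in their argument in the presence of holes, and B\'erard and Helffer \cite{BH} gave a complete proof for simply connected domains.

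Recently Chen, Long and Zhang proved
$$m(\la_k)\le k\quad\text{for}\quad k\ge3,$$
first for convex domains \cite{CLZ1} and then for all bounded domains \cite{CLZ2}. They showed that equality occurs for a disk with suitable holes, whose number may depend on $k$. For simply connected domains they proved $m(\la_2)\le2$ in \cite{CLZ3}; the convex case is due to Lin \cite{Li}. For $k\ge3$ we know of no earlier bound below $k$, even for convex domains.

We show that linear growth cannot occur when the topology is fixed, and we find the exact maximum when there are no holes.

\begin{stm}{Theorem A.}
Let $k\ge1$.
\begin{enumerate}
\item If $D$ is simply connected, then
$$m(\la_k)\le\big\lfloor\sqrt{2k}+\tfrac12\big\rfloor .$$
\item Equality holds in {\rm(1)} for some star-shaped domain with real analytic boundary. More precisely, for each $m\ge1$ there is such a domain with
$$m(\la_k)=m\quad\text{for}\quad \tbinom m2<k\le\tbinom{m+1}2 .$$
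\item If $D$ has $h\ge1$ holes, then
$$m(\la_k)\le h+\sqrt{h^2+4h(k-1)} .$$
\end{enumerate}
\end{stm}

The two upper bounds are consequences of Theorem B in Section 2.

\para{1.2. Remarks.}
The maxima for simply connected domains are $1,2,2,3,3,3,4,4,4,4,\dots$. These are also the multiplicities of the Dirichlet eigenvalues of the round hemisphere. The case $k=2$ of (1) is the bound of \cite{CLZ3}, which our proof does not use.

Let $\mathcal M_h(k)$ be the largest value of $m(\la_k)$ among domains with at most $h$ holes. By Theorem A, $\mathcal M_h(k)$ has order $\sqrt k$ for every fixed $h$. The question of the growth of the maximal multiplicity was raised in \cite{HMN}, where square root growth is mentioned as a possibility. The bound in (3) is smaller than $k$ as soon as $k\ge6h$. So for $k\ge3$ a domain with $m(\la_k)=k$ must have more than $k/6$ holes. We do not determine $\mathcal M_h(k)$ exactly for $h\ge1$, and we do not claim that the dependence on $h$ in (3) is optimal.

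The proof uses the flat Laplacian in an essential way. With a potential, (1) already fails for $k=2$ on the disk \cite{LN}.

We make no use of Courant's theorem. Instead we construct test functions from the eigenfunctions and a Laplace eigenvalue $\la$ is shown to have many eigenvalues below it. One ingredient is the stream function of two solutions, which is also a main tool in \cite{CLZ2,CLZ3}. Other borrowed ideas are credited where they appear.

Section 2 contains Theorem B, the boundary estimates, and a way of cutting $D$ into conformal half planes. Theorem B is proved in Section 3. The extremal domains are constructed in Section 4.

\section{Basics and the reduction to Theorem B}

\para{2.1.}
For an eigenvalue $\la$ put
$$Q(\phi)=\int_D\big(|\nabla\phi|^2-\la\phi^2\big),\qquad\phi\in H^1_0(D).$$
The number of eigenvalues below $\la$, counted with multiplicity, is the largest dimension of a space on which $Q$ is negative definite.

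\begin{stm}{Theorem B.}
Let $D$ have $h<\infty$ holes and put $\ell=\max\{1,2h\}$. If $\la$ has multiplicity $m$, then at least
$$\sum_{a\ge1}\max\{m-a\ell,0\}$$
eigenvalues are strictly smaller than $\la$.
\end{stm}

At most $k-1$ eigenvalues are smaller than $\la_k$. For $h=0$ we get $\binom m2\le k-1$, which is Theorem A(1). In general the sum is at least $m(m-\ell)/(2\ell)$, and this gives Theorem A(3).

\para{2.2. The conformal model.}
A hole consisting of one point can be filled in without changing $H^1_0(D)$, and this only strengthens Theorem B. So assume there are no such holes. By the theorems of Riemann and Koebe there is a conformal map $f:B\to D$, where $B$ is the unit disk with $h$ disjoint closed disks removed. Let $\Gamma_0$ be the unit circle and $\Gamma_1,\dots,\Gamma_h$ the other boundary circles. For $\zeta\in B$ put
$$\delta=\dist(\zeta,\p B),\qquad r=|\zeta-1|,\qquad \tau=i\,\frac{1-\zeta}{1+\zeta}.$$
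Then $\delta\le r$, and near $\zeta=1$ we have $r\asymp|\tau|$ and $\delta\asymp\Im\tau$.

We identify functions on $D$ with functions on $B$. This identifies $H^1_0(D)$ with $H^1_0(B)$. In all estimates, gradients and norms of forms refer to $\zeta$. An element of $U=U(\la)$ solves $-\Delta u=Vu$ in $B$, where $V=\la|f'|^2$. Since $f'\in L^2(B)$, the mean value inequality gives
\begin{equation}
\delta^2V\to0\quad\text{as}\quad\delta\to0.\tag{2.1}
\end{equation}

\begin{stm}{2.3. Lemma.}
Every $u\in U$ satisfies $|u|+\delta|\nabla u|\le C\delta^{3/4}$.
\end{stm}

\begin{proof}
Work in a thin collar $\{\delta<\delta_0\}$. By (2.1) we have $-\Delta\delta^{3/4}\ge V\delta^{3/4}$ there. By Hardy's inequality, also $\int V\psi^2\le\frac12\int|\nabla\psi|^2$ for $\psi\in H^1_0$ of the collar. Choose $C$ with $|u|\le C\delta^{3/4}$ on $\{\delta=\delta_0\}$. Testing with $\psi=(\pm u-C\delta^{3/4})_+$ shows that $\psi=0$. The gradient bound follows from interior estimates on disks of radius $\delta/2$.
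\end{proof}

For an integer $n\ge0$ let $U_n$ be the space of all $u\in U$ such that
\begin{equation}
|u|+\delta|\nabla u|\le C\,\delta^{3/4}\,r^{\,n-1/4}\quad\text{in }B\tag{2.2}
\end{equation}
for some $C$. For a smooth boundary the next statement follows at once from Taylor's formula. Related expansions for rough domains are given in \cite[Section 3]{CLZ3}.

\begin{stm}{2.4. Proposition.}
The codimension of $U_n$ in $U$ is at most $n$.
\end{stm}

\begin{proof}
Write $\tau=e^{-t+i\theta}$ with $(t,\theta)\in\R\times(0,\pi)$. For large $T$ the equation on $\{t>T\}$ reads $-\Delta u=Wu$. By (2.1), $\sup_{t>T}W\sin^2\theta\to0$ as $T\to\infty$. Put $W=0$ for $t\le T$.

Let $X_s$ be the Banach space of measurable functions with $|v|\le Ce^{-st}\sin^{3/4}\theta$, and fix $s=n+\frac12$. Near $\zeta=1$ the bound on $|u|$ in (2.2) is the bound defining $X_s$. The bound on $\nabla u$ follows from it as in 2.3.

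The Green function of the strip and its modification are
\begin{align*}
G&=\sum_{j\ge1}\frac{e^{-j|t-t'|}}{\pi j}\sin j\theta\,\sin j\theta',&
G_n&=G-\sum_{j=1}^n\frac{e^{-j(t-t')}}{\pi j}\sin j\theta\,\sin j\theta'.
\end{align*}
Since $-\Delta\sin^{3/4}\theta\ge\frac3{16}\sin^{-5/4}\theta$, the operator $G$ is bounded from $\sin^{-2}\theta\cdot X_0$ to $X_0$. Moreover
\begin{align*}
|G_n|&\le G+C\sin\theta\sin\theta'&&\text{for }|t-t'|\le1,\\
e^{s(t-t')}|G_n|&\le Ce^{-|t-t'|/2}\sin\theta\sin\theta'&&\text{for }|t-t'|\ge1.
\end{align*}
Hence $G_n$ is bounded from $\sin^{-2}\theta\cdot X_s$ to $X_s$. Fix $T$ so that $GW$ is a contraction of $X_0$ and $G_nW$ is a contraction of $X_s$.

Let $\chi(t)$ be a smooth cutoff, equal to $0$ for $t\le T+1$ and to $1$ for $t\ge T+2$. For $u\in U$ put $g=(-\Delta-W)(\chi u)$. By 2.3, $g$ is $O(\sin^{-1/4}\theta)$, and it vanishes unless $T+1\le t\le T+2$. Also $\chi u\in X_0$ and $\chi u=G(W\chi u+g)$, since the difference of the two sides is bounded, harmonic, and zero on the boundary.

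Let $v\in X_s$ be the solution of $v=G_n(Wv+g)$. It depends linearly on $u$. The function $Wv+g$ vanishes for $t<T$ and is $O(e^{-st}\sin^{-5/4}\theta)$. So we may impose on $u$ the $n$ linear conditions
$$\iint e^{jt}\sin j\theta\,(Wv+g)\,dt\,d\theta=0,\qquad j=1,\dots,n.$$
If they hold, then $v=G(Wv+g)\in X_0$. Uniqueness in $X_0$ gives $\chi u=v\in X_s$, so $u\in U_n$.
\end{proof}

\para{2.5. Faces.}
Consider functions $P$ which are holomorphic near $\overline B\setminus\{1\}$, real on $\p B\setminus\{1\}$, and have at most a pole of order $\ell$ at $1$. Let $\mathcal V$ be the space of their imaginary parts $v=\Im P$. Then
$$\dim\mathcal V\ge\ell-h.$$
Indeed, correct each of the functions $\Im\tau^{-j}$, $1\le j\le\ell$, by a bounded harmonic function so that it vanishes on $\p B\setminus\{1\}$. A linear combination with zero flux through $\Gamma_1,\dots,\Gamma_h$ has a single valued conjugate, and it lies in $\mathcal V$ by Schwarz reflection.

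Let $0\ne v\in\mathcal V$. Then $P=c\tau^{-q}+\cdots$ with $1\le q\le\ell$ and $0\ne c\in\R$. Near $1$ the set $\{v\neq0\}\subset B$ consists of $q$ \emph{sectors} of alternating signs, which we number by increasing $\arg\tau$. The components of $\{v\ne0\}$ in $B$ are the \emph{faces}. They are separated by finitely many analytic arcs, the \emph{cuts}, on which $P$ is real. By the maximum principle every face contains a sector.

\begin{stm}{2.6. Proposition.}
One can choose $P$ so that each face contains exactly one sector. Then $P$ maps each face conformally onto a half plane.
\end{stm}

For $h=0$ simply take $P=1/\tau$. In general we apply the Borsuk--Ulam theorem to a stratification, in the manner of S\'evennec \cite{Se}.

\begin{proof}
The map $P$ is proper from a face to a half plane, and its degree is the number of sectors in that face. So the second assertion follows from the first.

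Call two sectors equivalent if they lie in the same face. Put $\df(v)=q-\#\{\text{faces}\}$. This is the number of sectors which are not the last of their class. Suppose sector $s$ is not the last of its class. Then sector $s+1$ lies in another face, and by the Jordan curve theorem it is the first of its class. The class of sector $1$ does not arise in this way. Hence $\df(v)\le\#\{\text{faces}\}-1$, that is,
$$\df(v)\le j_0:=\lfloor(\ell-1)/2\rfloor<\ell-h\le\dim\mathcal V .$$
If $\df(v)>0$, let $\operatorname{sgn}(v)$ be the sign of $v$ in the first sector whose class has more than one element. Clearly $\operatorname{sgn}(-v)=-\operatorname{sgn}(v)$.

We claim that $\operatorname{sgn}$ is locally constant on each set $\{\df=j\}$, $j\ge1$. Fix $v$ and a small $\rho>0$. In sector $s$ take the middle radial segment $I_s$, running from $|\tau|=\rho$ to $|\tau|=\rho/2$. On $I_s$ the function $v$ has no zero, and at the inner end $|v|>\max_{|\tau|=\rho}|v|$. Both properties persist for $v'$ near $v$. By the maximum principle, $I_s$ can therefore be continued inside $\{v'\ne0,\ |\tau|<\rho\}$ to an arc which ends at $1$ in some sector $\iota(s)$ of $v'$. Consecutive arcs carry opposite signs, so they are disjoint. Thus $\iota$ is strictly increasing, and it preserves signs.

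A path joining $I_s$ to $I_{s'}$ in a face of $v$ also lies in a face of $v'$, if $v'$ is close enough to $v$. So $\iota$ takes equivalent sectors to equivalent sectors. Hence $\df(v')\ge\df(v)$. If equality holds, the classes of $v'$ with more than one element are exactly the images of those of $v$, and so $\operatorname{sgn}(v')=\operatorname{sgn}(v)$. This proves the claim.

Suppose now that $\df\ge1$ on the unit sphere of $\mathcal V$. Let $A_j$ be the part of the sphere where $\df=j$ and $\operatorname{sgn}=+$. Put $g_j=\dist(\cdot,-A_j)-\dist(\cdot,A_j)$, or $g_j=0$ if $A_j$ is empty. This function is odd and continuous, and by the claim it has no zero on $A_j\cup(-A_j)$. So $(g_1,\dots,g_{j_0})$ is an odd map from the sphere to $\R^{j_0}\setminus\{0\}$. Since $j_0<\dim\mathcal V$, this contradicts the Borsuk--Ulam theorem.
\end{proof}

\section{Proof of Theorem B}

\para{3.1.}
Here is the idea. We write an eigenfunction as the real part of a complex solution $F_0$, which plays the role of a holomorphic function. This is in the spirit of Vekua's theory \cite{Ve}. If the eigenfunction vanishes to high order at the boundary point $1$, so does $F_0$, and we can multiply $F_0$ by a power of $P$. The real parts of sums of such products lie in $H^1_0$. On them, $Q$ turns out to be minus a sum of squares. Proposition 2.4 tells us how many there are.

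A reader interested only in simply connected domains may take $P=1/\tau$. There is then one face and no cut.

\para{3.2. Stream functions.}
Fix $P$ as in 2.6. Let $\widetilde B$ be the universal cover of $\overline B$, and fix a point $o$ over $1$. Each face is simply connected, so it has a unique lift whose sector lies at $o$. The closure of this lift is compact and contains no other point over $1$. A function on $\widetilde B$ thus defines a function on each face. Estimates on $\widetilde B$ are meant locally uniformly away from the points over $1$ other than $o$.

Let $\alpha$ be a closed $1$-form in the interior of $\widetilde B$. Suppose that
\begin{equation}
|\alpha|\le C\delta^{-1/4}r^{\,\nu-3/4},\qquad\nu>0.\tag{3.1}
\end{equation}
Then $\alpha$ has a primitive which is $O(r^\nu)$. Near $o$ one sees this by integrating first along the imaginary $\tau$-axis and then along a circle $|\tau|=\text{const}$. Elsewhere one uses that $\delta^{-1/4}$ is integrable along normals to the boundary.

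From now on $\p$, $\bp$, $\Delta$ and primes refer to the coordinate $z=f(\zeta)$ of $D$. Put $\mu=\sqrt\la/2$, so that the eigenvalue equation becomes
\begin{equation}
\p\bp g=-\mu^2g .\tag{3.2}
\end{equation}
The Hodge star is given by $*dz=-i\,dz$ and $*d\bar z=i\,d\bar z$. For complex solutions $g_1,g_2$ of (3.2), the form $*(g_1\,dg_2-g_2\,dg_1)$ is closed. If it satisfies (3.1), let $\sigma(g_1,g_2)$ be its primitive vanishing at $o$. Then
\begin{equation}
\p\sigma=-i(g_1\p g_2-g_2\p g_1),\qquad\bp\sigma=i(g_1\bp g_2-g_2\bp g_1).\tag{3.3}
\end{equation}

\begin{stm}{3.3. Lemma.}
To each $u\in U_n$ one can assign, linearly in $u$, smooth functions $F_0,F_1,\dots$ in the interior of $\widetilde B$ such that
\begin{gather}
\Re F_0=u,\qquad\bp F_j=-\mu F_{j+1},\qquad\p F_{j+1}=\mu F_j\qquad(j\ge0),\tag{3.4}\\
\Big(\sum_{j\ge0}|F_j|^2\Big)^{1/2}+\delta|\nabla F_0|\le Cr^{\,n+1/2}.\tag{3.5}
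\end{gather}
On compact subsets of the interior, the $F_j$ and their derivatives decay faster than any power of $j$.
\end{stm}

\begin{proof}
For $\omega=e^{i\vartheta}$ consider the plane wave $E_\omega=\exp\big(\mu(\omega\bar z-\bar\omega z)\big)$. It solves (3.2), it has modulus one, and $|\nabla E_\omega|\le C|f'|\le C/\delta$. By (2.2) the form $*(E_\omega\,du-u\,dE_\omega)$ satisfies (3.1) with $\nu=n+\frac12$. So do its derivatives with respect to $\vartheta$, since $z$ is bounded. Therefore
$$\Phi_\omega=u+iE_\omega^{-1}\sigma(E_\omega,u)$$
is jointly smooth in $(z,\vartheta)$, and $\Phi_\omega=O(r^{n+1/2})$ uniformly in $\omega$. From (3.3) we get
$$\p\Phi_\omega=\mu\bar\omega\,\Phi_\omega+2\,\p u,\qquad\bp\Phi_\omega=-\mu\omega\,\Phi_\omega+2\mu\omega\,u .$$
Put $F_j=\frac1{2\pi}\int_0^{2\pi}\Phi_\omega\,\omega^j\,d\vartheta$. The two differential equations in (3.4) follow. Since $\overline{E_\omega}=E_{-\omega}$, we have $\overline{\Phi_\omega-u}=-(\Phi_{-\omega}-u)$. Hence $F_0-u$ is imaginary.

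Bessel's inequality bounds the first term in (3.5). For the second term, the formulas for $\p\Phi_\omega$ and $\bp\Phi_\omega$ give $|\nabla F_0|\le C\big(|\nabla u|+|f'|(|u|+\sup_\omega|\Phi_\omega|)\big)$. The rapid decay follows from smoothness in $\vartheta$.
\end{proof}

\para{3.4. The test functions.}
Take $u_a\in U_{a\ell}$ for $a=1,\dots,m$. Let $F_{a,j}$ be the functions assigned to $u_a$ by 3.3, and write $F_{a,0}=u_a+i\tilde u_a$. Put $p_a=P^a$, and define on each face
$$\phi=\Re\sum_ap_aF_{a,0}=\sum_a\big(u_a\Re p_a-\tilde u_a\Im p_a\big),\qquad w_j=\sum_ap_a'F_{a,j}.$$

On a cut we have $\phi=\sum p_au_a$ from both sides. So $\phi$ is continuous and piecewise smooth in $B$. Since $p_a$ is real on $\p B$ and has a pole of order at most $a\ell$,
\begin{equation}
|p_a|+r|\nabla p_a|\le Cr^{-a\ell},\qquad|\Im p_a|\le C\delta\,r^{-a\ell-1}.\tag{3.6}
\end{equation}
Together with (2.2), (3.5) and $\delta\le r$, this gives
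\begin{equation}
|\phi|+\delta|\nabla\phi|\le C\delta^{3/4}r^{-1/4}.\tag{3.7}
\end{equation}
So $\nabla\phi$ and $\phi/\delta$ lie in $L^2(B)$, and $\phi\in H^1_0(D)$.

\begin{stm}{3.5. Proposition.}
For these functions,
$$Q(\phi)=-2\int_D\sum_{j\ge1}|w_j|^2 .$$
\end{stm}

\begin{proof}
\emph{A local identity.} Put
$$H_{ab}=\sum_{j\ge1}\overline{F_{a,j}}\,F_{b,j},\qquad T_{ab}=-u_aF_{b,0}+i\,\sigma(u_a,F_{b,0}).$$
By (3.4), $F_{b,0}$ solves (3.2). By (2.2) and (3.5), the form defining $\sigma(u_a,F_{b,0})$ satisfies (3.1) with $\nu=(a+b)\ell+1$. Hence
\begin{equation}
|H_{ab}|+|T_{ab}|\le Cr^{(a+b)\ell+1}.\tag{3.8}
\end{equation}
By (3.4) the series for $\bp H_{ab}$ telescopes, and $\bp T_{ab}$ is computed from (3.3):
\begin{align*}
\bp H_{ab}&=\mu\sum_{j\ge1}\big(\overline{F_{a,j-1}}F_{b,j}-\overline{F_{a,j}}F_{b,j+1}\big)=\mu\,\overline{F_{a,0}}\,F_{b,1},\\
\bp T_{ab}&=-2u_a\,\bp F_{b,0}=\mu\,(F_{a,0}+\overline{F_{a,0}})\,F_{b,1}.
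\end{align*}
Define
$$Y=\sum_{a,b}p_b'\,\big((\bar p_a-p_a)H_{ab}+p_aT_{ab}\big).$$
Then
$$\bp Y=\sum_{a,b}\overline{p_a'}\,p_b'H_{ab}+\mu w_1\sum_a\big(\bar p_a\overline{F_{a,0}}+p_aF_{a,0}\big)=\sum_{j\ge1}|w_j|^2+2\mu\,\phi\,w_1 .$$
On the other hand $(\p\bp+\mu^2)(p_aF_{a,0})=-\mu p_a'F_{a,1}$, so $(\Delta+\la)\phi=-4\mu\Re w_1$.

Let $dA$ be the area element of $D$. Since $d\,\Im(Y\,dz)=2\Re\bp Y\,dA$, the form
$$\Theta=\phi\,{*d\phi}+\Im(Y\,dz)$$
satisfies, in each face,
\begin{equation}
d\Theta=d\phi\wedge{*d\phi}+\Big(2\sum_{j\ge1}|w_j|^2-\la\phi^2\Big)dA.\tag{3.9}
\end{equation}
We integrate (3.9) over the parts of the faces lying in $\{\delta>\ep\}$ and apply Stokes' theorem. It remains to show that the boundary terms tend to zero with $\ep$.

\emph{The cuts.} We have
$$\Im T_{ab}=-u_a\tilde u_b+\sigma_{ab},\qquad\text{where }\sigma_{ab}=\sigma(u_a,u_b).$$
The form $d\sigma_{ab}$ is defined on $B$, and it is $O(\delta^{1/2})$ by 2.3. Hence its periods vanish. So $\sigma_{ab}$ is a continuous function on $\overline B$. It is constant on each $\Gamma_i$ and zero on $\Gamma_0$.

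Along a cut, $p_a$ and the tangential part of $dp_a$ are real. Using $*dp_b=-i\,dp_b$, we find for the tangential parts
\begin{align*}
\phi\,{*d\phi}&=\sum_{a,b}p_au_a\,(p_b\,{*du_b}+\tilde u_b\,dp_b),\\
\Im(Y\,dz)&=\sum_{a,b}p_a\,(-u_a\tilde u_b+\sigma_{ab})\,dp_b .
\end{align*}
The terms with $\tilde u_b$ cancel in the sum, and everything that remains is single valued on $B$. So the contributions of the two sides of each cut cancel.

\emph{The circles $\{\delta=\ep\}$.} By (3.6)--(3.8), $\Theta$ is bounded on $B$. Let $\zeta$ tend to a point of $\p B$ which is neither $1$ nor the end of a cut. Then $\phi\,{*d\phi}\to0$, $\bar p_a-p_a\to0$ and $u_a\tilde u_b\to0$. The functions $H_{ab}$ and $T_{ab}$ stay bounded, and the tangential part of $p_a\,dp_b$ has a real limit. By dominated convergence, the integral of $\Theta$ over the circle next to $\Gamma_i$ tends to
$$\int_{\Gamma_i}\sum_{a,b}\sigma_{ab}\,P^a\,d(P^b).$$
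For $i=0$ the integrand is zero. For $i\ge1$ the $\sigma_{ab}$ are constants and $P^a\,d(P^b)$ is exact, so the integral again vanishes.
\end{proof}

\para{3.6. End of the proof of Theorem B.}
We show that $Q(\phi)<0$ unless all $u_a$ are zero. Suppose $Q(\phi)=0$, and let $c$ be the largest index with $u_c\ne0$. By 3.5, $w_j=0$ on each face for all $j\ge1$. Put
$$w_j^{(s)}=\sum_{a\ge s}\frac{a!}{(a-s)!}\,P^{a-s}F_{a,j}.$$
Then $w_j=P'w_j^{(1)}$, and (3.4) gives $\p w_j^{(s)}=P'w_j^{(s+1)}+\mu w_{j-1}^{(s)}$ for $j\ge1$. By induction on $s$, we get $w^{(s)}_j=0$ whenever $j\ge s\ge1$. For $j=s=c$ this says $F_{c,c}=0$. Applying $\p^{\,c}$ gives $F_{c,0}=0$ on every face. Hence $u_c=0$, a contradiction.

So the linear map $(u_1,\dots,u_m)\mapsto\phi$ is injective on $\prod_aU_{a\ell}$, and $Q$ is negative definite on its image. By 2.4, $\dim U_{a\ell}\ge\max\{m-a\ell,0\}$. \qed

\section{Domains with maximal multiplicity}

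\para{4.1.}
We prove Theorem A(2). For $m=1$ take a disk. For $m\ge2$ we build a domain out of $n=\binom{m+1}2$ almost congruent petals which meet in a small junction. Its lowest $n$ eigenvalues are governed by an $n\times n$ matrix. We first find a matrix of the right form whose kernel has dimension at least $m$ and can be kept under perturbation. Then we adjust the sizes of the petals. This general strategy is due to Colin de Verdi\`ere \cite{CV}; three attached rooms are tuned in a similar way in \cite{CLZ3}.

Put $p=\lceil m/2\rceil$. For $j=1,\dots,p$ let
\begin{align*}
N&=m,&\alpha_j&=(j-1)/N&&\text{if $m$ is odd},\\
N&=m+1,&\alpha_j&=j/N&&\text{if $m$ is even}.
\end{align*}
Then $n=Np$ and $0\le\alpha_j<\frac12$. The numbers $\pm\alpha_j$ represent exactly $m$ classes modulo $1$.

For small $\kappa>0$ consider the $n$ points
$$\zeta_{l,a}=\exp\big(2\pi i\,(l+\kappa a)/N\big),\qquad l\in\mathbb Z/N,\quad a=1,\dots,p.$$
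Let $K$ be the matrix indexed by these points, with zero diagonal and off-diagonal entries $|\zeta-\zeta'|^{-2}$. Call a real symmetric matrix \emph{invariant} if it commutes with the shift $l\mapsto l+1$.

\begin{stm}{4.2. Proposition.}
For suitable $\kappa$ there is a neighborhood $\mathcal O$ of $K$ among the invariant matrices with zero diagonal, and a bounded continuous map $\Psi$ from $\mathcal O$ to the invariant diagonal matrices, such that
$$\dim\ker\big(\Psi(K')-K'\big)\ge m\quad\text{for all }K'\in\mathcal O .$$
\end{stm}

\begin{proof}
For $\alpha\in\frac1N\mathbb Z$, an invariant matrix acts on the vectors $(e^{-2\pi i\alpha l}v_a)$ by a Hermitian $p\times p$ block. The blocks for $\alpha$ and $-\alpha$ are complex conjugate. So it suffices to make the blocks for $\alpha_1,\dots,\alpha_p$ singular.

By the formula $\pi^2/\sin^2\pi x=\sum_{q\in\mathbb Z}(x+q)^{-2}$, the block of $K$ is $(N/2\pi\kappa)^2(K^0+K^\alpha)$. Here $K^0_{ab}=(a-b)^{-2}$ for $a\ne b$, $K^0_{aa}=0$, and
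$$K^\alpha_{ab}=\kappa^2R_\alpha\big(\kappa(a-b)\big),\qquad R_\alpha(x)=\sum_{q\ne0}\frac{e^{2\pi i\alpha q}}{(q+x)^2}.$$

\emph{Reduction to $p$ scalar equations.} Our unknowns are real numbers $S,w_0,\dots,w_{p-2}$. We put $w_{p-1}=1$. Define $v\in\R^p$ and a diagonal matrix $\Lambda$ by
$$\sum_av_a\,a^s=\kappa^{p-1-s}w_s\quad(0\le s\le p-1),\qquad\big((\Lambda-K^0)v\big)_a=\kappa^{2p}S\,a^{p-1}.$$
At $\kappa=0$ we have $v_a=\prod_{b\ne a}(a-b)^{-1}\ne0$. So $v$ and $\Lambda$ are analytic in $(\kappa,S,w)$ for $\kappa$ near $0$.

At $\kappa=0$ the kernel of $\Lambda-K^0$ is spanned by $v$. To see this, write a real vector as $y_a=g(a)v_a$, where $g$ is a polynomial with $\deg g<p$. Then
$$\langle y,(\Lambda-K^0)y\rangle=\frac12\sum_{a\ne b}v_av_b\Big(\frac{g(a)-g(b)}{a-b}\Big)^2=-\frac12\sum_av_a^2\,g'(a)^2 .$$
Indeed, the squared quotient is a polynomial in $(a,b)$ of degree at most $2p-4$, so its sum against $v_av_b$ over all pairs $(a,b)$ is zero. The last expression is negative unless $g$ is constant.

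For small $\kappa$ we can therefore form the Schur complement of $\Lambda-K^0-K^\alpha$ on the line through $v$, relative to a fixed complementary subspace. Taylor expansion of $R_\alpha$ gives
$$K^\alpha v=O(\kappa^{p+1}),\qquad\langle v,K^\alpha v\rangle=\kappa^{2p}\mathcal R_w(\alpha)+O(\kappa^{2p+1}),$$
where
$$\mathcal R_w(\alpha)=\sum_{s,t=0}^{p-1}(-1)^t\,\frac{w_sw_t}{s!\,t!}\,R_\alpha^{(s+t)}(0).$$
So the Schur complement equals $\kappa^{2p}\big(S-\mathcal R_w(\alpha)+O(\kappa)\big)$, with an analytic remainder. It is enough to find a nondegenerate solution of the $p$ equations
\begin{equation}
\mathcal R_w(\alpha_j)=S,\qquad j=1,\dots,p.\tag{4.1}
\end{equation}
The implicit function theorem then gives a nondegenerate zero of the $p$ Schur complements for some small $\kappa>0$. Applying it again, with $\kappa$ fixed and $K'$ as parameter, gives $\Psi$.

\emph{Solution of (4.1).} The Fourier series of the Bernoulli polynomials $\mathrm B_s$ gives, for $0\le\alpha\le1$,
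$$R_\alpha^{(s)}(0)=4\pi^2(-2\pi i)^s\,\frac{\mathrm B_{s+2}(\alpha)}{s+2}.$$
The terms of $\mathcal R_w$ with $s+t$ odd cancel in pairs. So $\mathcal R_w$ is a real polynomial of degree $2p$ in $\alpha$, invariant under $\alpha\mapsto1-\alpha$. Its leading coefficient $c>0$ does not depend on $w$. Since $\mathrm B_s(\alpha+1)-\mathrm B_s(\alpha)=s\alpha^{s-1}$,
\begin{equation}
\mathcal R_w(\alpha+1)-\mathcal R_w(\alpha)=4\pi^2\alpha\,W(\alpha)W(-\alpha),\quad
W(\alpha)=\sum_{s=0}^{p-1}\frac{w_s}{s!}(2\pi i\alpha)^s.\tag{4.2}
\end{equation}
The system (4.1) says that $\mathcal R_w-S$ equals
$$\Pi(\alpha)=c\prod_{j=1}^p(\alpha-\alpha_j)(\alpha-1+\alpha_j).$$

Since $\Pi(\alpha+1)=\Pi(-\alpha)$, the polynomial $\Pi_1(\alpha)=\big(\Pi(\alpha+1)-\Pi(\alpha)\big)/(4\pi^2\alpha)$ is even. It is positive for $\alpha>0$, because
$$(\alpha+\alpha_j)(\alpha+1-\alpha_j)>|\alpha-\alpha_j|\,|\alpha-1+\alpha_j| .$$
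It is also positive at $0$: the roots of $\Pi$ are simple and lie in $[0,1]$, so $\Pi'(0)<0$.

Thus $\Pi_1$ has exactly $p-1$ roots in the upper half plane, and they form a set symmetric about the imaginary axis. Let $W$ be the polynomial with these roots and with $w_{p-1}=1$. Then the $w_s$ are real and $W(\alpha)W(-\alpha)=\Pi_1(\alpha)$; the leading coefficients agree by (4.2). Hence $\mathcal R_w-\Pi$ is a periodic polynomial, that is, a constant $S$. This solves (4.1).

Finally, let $(\dot S,\dot w)$ solve the linearized system. Then $\dot{\mathcal R}-\dot S$ has degree less than $2p$ and vanishes at the $2p$ roots of $\Pi$, so it is zero. By (4.2), $\dot W(\alpha)W(-\alpha)+W(\alpha)\dot W(-\alpha)=0$. But $W(\alpha)$ and $W(-\alpha)$ are coprime, and $\deg\dot W<\deg W$. So $\dot W=0$, and then $\dot S=0$.
\end{proof}

\para{4.3. The domains.}
Fix $\kappa$ as in 4.2 and rename the points $\zeta_1,\dots,\zeta_n$. The model petal $D_*$ is the image of the half plane $\mathbb H=\{\Re\xi>0\}$ under $\xi\mapsto(1+\xi)^{-1/n}$. Put $\la=\la_1(D_*)$, and choose $0<\beta<1$ with $(1+\beta)^2\la<\la_2(D_*)$.

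The parameters are numbers $s_j\in[1-\beta,1+\beta]$, constant on the orbits of the shift. They range over a cube of dimension $p$. All estimates below are uniform on this cube. For small $\ep>0$ put
$$t_j=s_j^{-n}\prod_{l\ne j}|\zeta_j-\zeta_l|^{-1},\qquad
f(\zeta)=\ep^{1/n}\,\zeta\prod_{j=1}^n\big(1-(1-\ep t_j)\bar\zeta_j\zeta\big)^{-1/n}.$$
The function $f$ is holomorphic near the closed unit disk, and $\Re(\zeta f'/f)>\frac12$ on that disk. So $f$ maps the unit disk conformally onto a star-shaped domain $D$ with analytic boundary. It commutes with the rotation by $2\pi/N$.

Near $\zeta_j$ use the coordinate $\xi$ given by $\zeta=\zeta_j(1-\ep t_j\xi)$. As $\ep\to0$, $f$ tends to $s_j(1+\xi)^{-1/n}$ times a constant of modulus one, locally uniformly in $\mathbb H$. Moreover, on the unit disk,
$$|f|\le C,\qquad|f'|\le C\ep^{1/n}\sum_j(\ep+|\zeta-\zeta_j|)^{-1-1/n}.$$
Let $Z\subset\mathbb H$ be a large closed hyperbolic disk, and let $Z_j\subset D$ be the image of $\{\xi\in Z\}$ in the $j$-th coordinate. Put $E=D\setminus\bigcup_jZ_j$. The bound on $f'$ gives
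\begin{equation}
|E|\le C\int_{\mathbb H\setminus Z}(1+|\xi|)^{-2-2/n},\tag{4.3}
\end{equation}
and this is as small as we please when $Z$ is large.

\para{4.4. Reduction to a matrix.}
Let $G$ be the Green function of $D$. We use the 3G inequality (compare \cite{CZ})
\begin{equation}
G(x,z)G(z,y)\le C\,G(x,y)\big(1+G(x,z)+G(z,y)\big),\tag{4.4}
\end{equation}
where $C$ is an absolute constant. To prove it, write $G=\frac1{2\pi}\log\coth(\rho/2)$ with $\rho$ the hyperbolic distance, and assume $\rho(x,z)\le\rho(z,y)$. If $\rho(x,z)\ge1$, the left side is at most $Ce^{-\rho(x,y)}\le CG(x,y)$. Otherwise $\rho(x,y)\le\min\{2\rho(z,y),\rho(z,y)+1\}$, which gives $G(z,y)\le CG(x,y)$.

Let $\eta>0$ be small. The domains $D$ are uniformly bounded, so $G(x,y)\le\frac1{2\pi}\log(C/|x-y|)$. By (4.3) and (4.4) we can choose $Z$ so large that, for all small $\ep$,
$$\la\int_EG(x,z)\,dz\le\eta,\qquad\la\int_EG(x,z)G(z,y)\,dz\le\eta\,G(x,y).$$
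Then $-\Delta-\la1_E$ is positive definite. By the Neumann series its Green function $G_E$ satisfies
\begin{equation}
G\le G_E\le(1+2\eta)\,G.\tag{4.5}
\end{equation}
Let $A$ be the operator with kernel $\la G_E$ on $\bigoplus_jL^2(Z_j)$. By the Birman--Schwinger principle, $Q$ and $I-A$ have the same nullity and the same number of negative directions.

Identify each $L^2(Z_j)$ unitarily with $L^2(Z)$ by means of $\xi$, and let $J_j=|\p f/\p\xi|$. For fixed $\ep$, the blocks $A_{jl}$ then depend continuously in norm on the parameters. The Green function of the unit disk is
$$\frac1{4\pi}\log\Big(1+\frac{(1-|\zeta|^2)(1-|\zeta'|^2)}{|\zeta-\zeta'|^2}\Big).$$
With (4.5), this shows that for fixed $Z$ and small $\ep$ the block $A_{jl}$ has the kernel
\begin{align}
&\la\,J_j(\xi)J_j(\xi')\,G_{\mathbb H}(\xi,\xi')\,\big(1+O(\eta)\big)&&\text{if }j=l,\notag\\
&\frac{\la\ep^2}{\pi}\,K_{jl}\;t_jJ_j(\xi)\Re\xi\;\,t_lJ_l(\xi')\Re\xi'\,\big(1+O(\eta)\big)&&\text{if }j\ne l.\tag{4.6}
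\end{align}
Here $G_{\mathbb H}$ is the Green function of $\mathbb H$, and the constants in $O(\eta)$ are absolute.

Take $\eta$ small, then $Z$ large, then $\ep$ small. Then $A_{jj}$, extended by zero to $L^2(\mathbb H)$, is as close as we please in norm to a copy of $s_j^2\la(-\Delta_{D_*})^{-1}$. The eigenvalues of that operator are $s_j^2\la/\la_i(D_*)$. So there is $c>0$, independent of $\ep$, with the following properties. The largest eigenvalue $\nu_j$ of $A_{jj}$ is at least $c$, and
\begin{equation}
\nu_j\ge1+c\ \text{ if }s_j=1+\beta,\qquad\nu_j\le1-c\ \text{ if }s_j=1-\beta.\tag{4.7}
\end{equation}
The rest of the spectrum of $A_{jj}$ lies below $1-c$.

Since $A_{jj}$ has a positive kernel, $\nu_j$ is simple and has a positive normalized eigenfunction $\varphi_j$. The equation $\varphi_j=\nu_j^{-1}A_{jj}\varphi_j$ bounds $\|\varphi_j\|_\infty$ from above, and hence $\|\varphi_j\|_1$ from below. So the numbers
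$$b_j=\sqrt{\la/\pi}\;t_j\int_Z\varphi_jJ_j\Re\xi$$
lie between two positive constants independent of $\ep$.

By (4.6) the off-diagonal blocks of $A$ are $O(\ep^2)$. Therefore $I-A\ge c/2$ on the orthogonal complement of $\varphi_1,\dots,\varphi_n$. Let $M$ be the Schur complement of $I-A$ on the span of the $\varphi_j$. It has the same nullity and the same number of negative directions as $Q$. It is invariant and continuous in the parameters, and
\begin{equation}
\begin{aligned}
M_{jj}&=1-\nu_j+O(\ep^4),\\
M_{jl}&=-\ep^2b_jb_lK_{jl}\big(1+O(\eta)\big)+O(\ep^4)\qquad(j\ne l).
\end{aligned}\tag{4.8}
\end{equation}

\para{4.5. Proof of Theorem A(2).}
Write the matrix $\big(M_{jl}/(\ep^2b_jb_l)\big)$ as $\Lambda(s)-K(s)$, where $\Lambda(s)$ is diagonal and $K(s)$ has zero diagonal. By (4.8), $K(s)\in\mathcal O$ on the whole cube, provided $\eta$ and then $\ep$ are small enough.

The continuous function $\Lambda(s)-\Psi(K(s))$ has $p$ independent entries, one for each orbit. Since $\Psi$ is bounded, (4.7) and (4.8) show that for small $\ep$ the entry with index $j$ is negative where $s_j=1+\beta$ and positive where $s_j=1-\beta$. By the Poincar\'e--Miranda theorem the function has a zero in the cube.

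For this value of $s$, Proposition 4.2 shows that $\la$ is an eigenvalue of $D$ of some multiplicity $m'\ge m$. Let $k_0$ be the number of eigenvalues below $\la$. Since $M$ has size $n$, we have $k_0+m'\le n$. By Theorem B, $k_0\ge\binom{m'}2$. Thus
$$\tbinom{m'+1}2\le k_0+m'\le\tbinom{m+1}2 .$$
It follows that $m'=m$ and $k_0=\binom m2$. So $\la_k=\la$ exactly for $\binom m2<k\le\binom{m+1}2$. These are the indices for which $\lfloor\sqrt{2k}+\frac12\rfloor=m$. \qed

\end{document}
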